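\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{definition}[propo]{Definition}
\newtheorem{theorem}[propo]{Theorem}
\newtheorem{remark}[propo]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\sS}{{\sf S}}
\newcommand{\sT}{{\sf T}}
\newcommand{\sU}{{\sf U}}
\newcommand{\up}[1]{\langle #1\rangle}

\title{T\^atonnement in Exchange Markets with Gross Substitutes\\
Converges in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
T\^atonnement is the classical model of price formation: each seller raises her
price when her good is over-demanded and lowers it otherwise. Since 1959 it has
been known to converge in exchange markets with gross substitutes.

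The speed of convergence is much less understood. The fast bounds known for
independent sellers require a Fisher market, or a market close to one. The
bounds for general exchange markets concern modified or centrally coordinated
processes, and grow polynomially with the number $n$ of goods.

We determine the speed for markets with weak gross substitutes and bounded price
elasticity. Started from equal prices, the standard rule keeps the demand for
\emph{every} good below $1+\eps$ times its supply after $O(\eps^{-2}\log^2n)$
rounds. The bound extends to arbitrary starting prices, and in that form it is
tight. A second local rule takes $O(\eps^{-1}\log n)$ rounds, which is optimal
among all local rules. With no bound on elasticity, a weak approximate
equilibrium can still be found in $O(\eps^{-2}\log^2n)$ rounds of parallel demand
queries. For linear exchange markets we obtain an FPTAS with near-linear work
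and, for fixed $\eps$, polylogarithmic depth.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In an exchange (or Arrow--Debreu) market, traders sell the goods they own and use
the proceeds to buy the goods they want. Walras suggested that such a market
finds its equilibrium by \emph{t\^atonnement}, in which each price moves in the
direction of the excess demand for its good. Arrow, Block and Hurwicz \cite{ABH}
proved that the continuous time process converges when the goods are \emph{gross
substitutes}. Uzawa \cite{Uzawa} studied convergence in discrete time. Some
restriction on demand is needed, since no price adjustment process is efficient
on all markets \cite{PY}.

For t\^atonnement to explain anything about a large economy, it must also be
fast, and the sellers must be able to run it without coordination. Cole and
Fleischer \cite{CF} gave the first polynomial bound for a rule of this kind. It
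depends on three parameters: the price elasticity of demand, the strength of
wealth effects, and the closeness of the market to a \emph{Fisher market}, in
which buyers hold fixed amounts of money. Money pulls prices towards their
equilibrium values. In a general exchange market, incomes move with prices and
this pull is absent. Equilibrium prices can moreover differ by a factor
exponential in $n$, so a potential function that weights goods by value says
little about cheap goods and their owners. To our knowledge, the following
question has remained open.
\begin{quote}
\emph{How many rounds do independent sellers need to reach an approximate
equilibrium in a general exchange market with gross substitutes?}
\end{quote}

We answer it using the idea behind Kanoria's FPTAS for bargaining networks
\cite{Kanoria}, which builds on \cite{KBBCM}. There, a local update is written as
a damped iteration of a map that is non-expansive in sup norm, and the iterates
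are kept inside a suitable invariant set. A theorem of Baillon and Bruck
\cite{BB} then bounds the largest local error by $O(1/\sqrt t)$, whatever the
size of the network. No contraction is needed, which is what makes the idea
suitable for markets without money.

\paragraph{Contributions.}
Our results for markets with weak gross substitutes are as follows.
\begin{itemize}
\item For the rule of \cite{CF}, only the first of the three parameters is needed
to bound excess demand. With elasticity at most $E$ and equal starting prices,
$O(E^2\eps^{-2}\log^2n)$ rounds suffice (Theorem~\ref{thm:main}). For constant
$E$, the general form of this bound is tight (Proposition~\ref{prop:tight}).
\item For constant $E$ and $n\ge\eps^{-2}$, the best local rule takes
$\Theta(\eps^{-1}\log n)$ rounds (Theorems~\ref{thm:anchor} and
\ref{thm:lower}).
\item With no assumption on elasticity or continuity of demand,
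$O(\eps^{-2}\log^2n)$ rounds of parallel queries give a weak approximate
equilibrium (Theorem~\ref{thm:parallel}).
\end{itemize}

One step of \cite{Kanoria} does not carry over. The bound of Baillon and Bruck is
proportional to the diameter of the orbit, which here can be of order $n$. We
prove a one-sided form of the bound, in which only upward movements count. Budget
constraints limit the upward movement of log-prices to $\ln n$.

\subsection{Model}
\label{subsec:model}

There are $n\ge2$ goods, each in unit supply. Trader $i$ has an endowment
$w_i\in\R_+^n$, where $\sum_iw_{ij}=1$, and a utility function
$u_i:\R^n_+\to\R_+$ that is continuous, concave and non-decreasing. At prices
$p\in(0,\infty)^n$ she demands a bundle $b_i(p)$ that maximizes $u_i$ among the
bundles costing at most $p\cdot w_i$. We take $b_i$ to be measurable. The
\emph{aggregate demand} is $d(p)=\sum_ib_i(p)$. Individual traders matter only in
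Theorem~\ref{thm:parallel}. Elsewhere we work with $d$ alone.

\begin{definition}
A \emph{WGS market} is a function $d:(0,\infty)^n\to\R_+^n$ with these
properties.
\begin{itemize}
\item[\textup{(H)}] Homogeneity: $d(cp)=d(p)$ for all $c>0$.
\item[\textup{(B)}] Budget constraint: $\sum_jp_jd_j(p)\le\sum_jp_j$.
\item[\textup{(GS)}] Weak gross substitutes: if $p\le p'$ coordinatewise and
$p_j=p'_j$, then $d_j(p)\le d_j(p')$.
\end{itemize}
It has \emph{elasticity at most $E$}, where $E\ge1$, if for each $j$ the quantity
$p_j^E\,d_j(p)$ is non-decreasing in $p_j$ when the other prices are fixed.
\end{definition}

The standard example is a market of traders with CES utilities, for which
\begin{align}
d_j(p)=\sum_i(p\cdot w_i)\,
\frac{c_{ij}\,p_j^{-\sigma_i}}{\sum_kc_{ik}\,p_k^{1-\sigma_i}}\,,
\qquad c_{ij}\ge0 .
\label{eq:ces}
\end{align}
Suppose $1\le\sigma_i\le E$ for all $i$. Raising a price cannot lower an income
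or raise a denominator, so \eqref{eq:ces} is a WGS market of elasticity at most
$E$. The case $\sigma_i=1$ is called Cobb--Douglas. Linear utilities, with ties
broken by a fixed order on goods, give a WGS market whose elasticity is in
general unbounded.

\begin{definition}
A \emph{local rule} produces prices $p^0,p^1,\ldots$ so that $p^t_j$ is a function
of $j$, $t$, the earlier prices $p^s_j$ and demands $d_j(p^s)$ of the same good
$(s<t)$, and a random string shared by all sellers. The function may depend on
$n$, $E$ and $\eps$, but not otherwise on the market.
\end{definition}

\subsection{Related work}
\label{subsec:related}

The closest work is that of Cole and Fleischer \cite{CF}, continued in
\cite{CFR}. For the markets they cover, they prove geometric convergence of the
prices themselves, even with asynchronous updates. Our conclusion concerns excess
demand, and it holds for all WGS markets of bounded elasticity. Later analyses of
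local t\^atonnement, such as \cite{CCD}, mostly treat Fisher markets.

For general WGS exchange markets, approximate equilibria can be computed by the
ellipsoid method \cite{CPV}. Codenotti, McCune and Varadarajan \cite{CMV} showed
that a discrete t\^atonnement takes polynomial time after a global transformation
of the market. Fleischer et al.\ \cite{FGKKS} gave a t\^atonnement-type
algorithm, for a class of markets defined through indirect utilities, whose
number of rounds is almost linear in $n$. The ascending price algorithm of Bei,
Garg and Hoefer \cite{BGH} uses only aggregate demand and is polynomial in
$\log(1/\eps)$, but it is centrally coordinated. Garg, Husi\'c and V\'egh
\cite{GHV} gave an auction algorithm, and Goktas and Greenwald \cite{GG} analyzed
an extragradient variant of t\^atonnement. We know of no earlier bound
polylogarithmic in $n$ for general WGS exchange markets, for any process.

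Linear exchange markets can be solved exactly in strongly polynomial time
\cite{GV}, and approximately by faster auction algorithms \cite{GK,GO}. All of
these are sequential. Proportional response dynamics are decentralized and are
known to converge in these markets \cite{BDR}, but we know of no polynomial bound
on the time they need to satisfy every trader.

\subsubsection{Relationship to non-expansive maps}

The link between gross substitutes and the sup norm goes back to \cite{ABH}.
Alvarez and Lucas \cite{AL} used the monotonicity of a multiplicative price
update in a model of trade. Dvijotham, Rabani and Schulman \cite{DRS} obtained
strict contraction in log-prices for Fisher markets. Lemma~\ref{lem:nonexp} below
is an instance of the principle of Crandall and Tartar \cite{CT} that a monotone
map which commutes with adding constants is non-expansive.

The recursion in the proof of Lemma~\ref{lem:rate} is essentially that of Baillon
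and Bruck \cite{BB}. Reading it as a random walk is an idea of Cominetti, Soto and
Vaisman \cite{CSV}. What we add is that the recursion never reverses the order of
a difference, so a one-sided hypothesis gives a one-sided conclusion. The same
observation applies to the analysis by Sabach and Shtern \cite{SS} of Halpern's
iteration \cite{Halpern}, which we use in Lemma~\ref{lem:anchor}.

\subsection{Outline of the paper}
Section~\ref{sec:main} states the results and derives the two main upper bounds
from four lemmas, which are proved in Section~\ref{sec:proofs}.
Section~\ref{sec:critical} explains why the analysis has to be one-sided. The
appendices treat unbounded elasticity, the two lower bounds, and asynchronous
updates.

\section{Main results}
\label{sec:main}

Throughout, $\eps\in(0,1)$. We use the usual notions of strong and weak
approximate equilibrium (cf.\ \cite{CPV,CMV}).

\begin{definition}
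Prices $p$ are an \emph{$\eps$-equilibrium} if $d_j(p)\le1+\eps$ for every good
$j$. They are a \emph{weak $\eps$-equilibrium} if there are bundles $\tilde b_i$
such that, for all $i$ and $j$,
\[
p\cdot\tilde b_i\le p\cdot w_i,\qquad
u_i(\tilde b_i)\ge(1-\eps)\,u_i(b_i(p)),\qquad
\sum_i\tilde b_{ij}\le1+\eps .
\]
\end{definition}

In either case, dividing all bundles by $1+\eps$ gives a feasible allocation in
which every trader, however poor, has at least $1-2\eps$ times the best utility
she can afford.

Table~\ref{tab:tat} shows the rule of \cite{CF,CFR}. We measure the starting point
by
\[
L=\ln\frac{\sum_kp^0_k}{\min_kp^0_k}\,.
\]
Thus $L\ge\ln n\ge\ln2$, and $L=\ln n$ for equal prices. This quantity does not
depend on the market.

\begin{table}[t]
\caption{The standard local price update}
\label{tab:tat}
\centering
\begin{tabular}{ll}
\hline
\multicolumn{2}{l}{\textsc{T\^atonnement}(starting prices $p^0$, step size
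$\lambda$)}\\
\hline
1: & For $t=0,1,2,\ldots$\\
2: & \quad For each good $j$, in parallel\\
3: & \qquad Observe the demand $d_j(p^t)$\\
4: & \qquad $p_j^{t+1}\leftarrow
p_j^t\,\bigl(1+\lambda\min\{d_j(p^t)-1,\,1\}\bigr)$\\
\hline
\end{tabular}
\end{table}

\begin{theorem}
\label{thm:main}
Run \textsc{T\^atonnement} with $0<\lambda\le1/(4E)$ on a WGS market of elasticity
at most $E$, from any positive prices. Then $p^t$ is an $\eps$-equilibrium for
every
\[
t\ge\frac{320\,E\,L^2}{\lambda\,\eps^2}\,.
\]
\end{theorem}

The theorem assumes nothing about how well the market is connected. It does not
even require an exact equilibrium to exist.

We work with log-prices $y=\ln p$. One round is the map $\sS:\R^n\to\R^n$ given by
\[
\sS y=y+f(y),\qquad
f_j(y)=\ln\bigl(1-\lambda+\lambda\min\{d_j(e^y),2\}\bigr).
\]
For $v\in\R^n$ let $\up v=\max\{0,v_1,\ldots,v_n\}$. This function is subadditive
and positively homogeneous. Call a map $\sU$ \emph{upper non-expansive} if
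$\up{\sU y-\sU x}\le\up{y-x}$ for all $x,y$. Such a map is also non-expansive in
sup norm, since $\|v\|_\infty=\max\{\up v,\up{-v}\}$.

If $d_j(e^y)>1+\eps$, then
$f_j(y)>\ln(1+\lambda\eps)\ge\lambda\eps/(1+\lambda\eps)\ge\frac45\lambda\eps$.
Hence
\begin{align}
\up{\sS y-y}\le\tfrac45\lambda\eps\quad\Longrightarrow\quad
e^y\text{ is an $\eps$-equilibrium.}
\label{eq:test}
\end{align}
We bound $\up{\sS y-y}$ in two steps.

\medskip
\noindent{\bf An invariant of \textsc{T\^atonnement}:}\\
The total value of the goods never grows. A price may therefore fall without
limit, but it cannot rise far above its starting value.

\begin{lemma}
\label{lem:invariant}
Let $V(y)=\sum_je^{y_j}$. Then $V(\sS y)\le V(y)$ for all $y$. Consequently the
convex set $\mathcal C=\{y:V(y)\le V(y^0)\}$ is mapped into itself by $\sS$. Every
$y\in\mathcal C$ satisfies $\up{y-y^0}\le L$.
\end{lemma}

\noindent{\bf Convergence of \textsc{T\^atonnement}:}\\
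A small step size plays the role of the damping factor in \cite{Kanoria}.

\begin{lemma}
\label{lem:nonexp}
Let $\alpha=2\lambda E\le1/2$ and $\sT y=y+f(y)/\alpha$, so that
$\sS y=(1-\alpha)y+\alpha\sT y$. Then $\sT$ and $\sS$ are upper non-expansive.
\end{lemma}

\begin{lemma}
\label{lem:rate}
Let $\sT:\R^n\to\R^n$ be upper non-expansive, let $0<\alpha\le1/2$, and let
$y^{s+1}=(1-\alpha)y^s+\alpha\sT y^s$. Suppose that $\up{y^s-y^0}\le L$ and
$\up{\sT y^s-y^s}\le L$ for all $s\ge0$. Then
\[
\up{y^{t+1}-y^t}\le10L\sqrt{\alpha/t}\qquad\text{for all }t\ge1/\alpha .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\sT$ and $\alpha$ from Lemma~\ref{lem:nonexp}. Lemma~\ref{lem:invariant}
gives $\up{y^s-y^0}\le L$. Also
$\up{\sT y^s-y^s}\le\lambda/\alpha\le1/2\le L$. For $t$ as in the theorem we have
$t\ge1/\alpha$, so Lemma~\ref{lem:rate} yields
\[
\up{\sS y^t-y^t}\le10L\sqrt{2\lambda E/t}\le\frac{10}{\sqrt{160}}\,\lambda\eps
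<\tfrac45\lambda\eps .
\]
Now apply \eqref{eq:test}.
\end{proof}

The dependence on $L$, $\lambda$ and $\eps$ cannot be improved. The next result is
proved in Appendix~\ref{app:tight}.

\begin{propo}
\label{prop:tight}
Let $\lambda\le1/8$, $\eps\le1/80$ and $h\ge\max\{700,\ln(1/\eps)\}$. There are a
WGS market of elasticity at most $2$, starting prices with $L=\Theta(h)$, and a
time $t=\Omega(L^2/(\lambda\eps^2))$ at which \textsc{T\^atonnement} is not at an
$\eps$-equilibrium. The implied constants are absolute.
\end{propo}

\subsection{An Optimal Local Algorithm}
\label{subsec:anchor}

Sellers can do better if each remembers her starting price. In \textsc{Anchored
T\^atonnement}, seller $j$ computes the price $q_j$ prescribed by line 4 of
Table~\ref{tab:tat}, and then posts
\[
p_j^{t+1}=(p^0_j)^{2/(t+3)}\,q_j^{(t+1)/(t+3)} .
\]
In log-prices this is the case $\sU=\sS$ of Halpern's iteration
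\begin{align}
y^{s+1}=(1-\beta_{s+1})\,y^0+\beta_{s+1}\,\sU y^s,\qquad\beta_s=\frac{s}{s+2}\,.
\label{eq:halpern}
\end{align}

\begin{lemma}
\label{lem:anchor}
Let $\sU$ be upper non-expansive and let $y^s$ follow \eqref{eq:halpern}. If
$\up{\sU y^s-y^0}\le D$ for all $s\le t$, then $\up{\sU y^t-y^t}\le4D/(t+2)$.
\end{lemma}

\begin{theorem}
\label{thm:anchor}
On a WGS market of elasticity at most $E$, \textsc{Anchored T\^atonnement} with
$\lambda=1/(4E)$ is at an $\eps$-equilibrium for every $t\ge20EL/\eps$.
\end{theorem}

\begin{proof}
The set $\mathcal C$ is convex, contains $y^0$, and is invariant under $\sS$. So it
contains all the points $y^s$ and $\sS y^s$. Lemma~\ref{lem:anchor} with $D=L$
gives $\up{\sS y^t-y^t}\le4L/t\le\frac45\lambda\eps$, and \eqref{eq:test} applies.
\end{proof}

From equal prices this is $O(E\eps^{-1}\log n)$ rounds. The matching lower bound,
proved in Appendix~\ref{app:lower}, holds already for $E=1$. It lets the rule
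choose its own starting prices.

\begin{theorem}
\label{thm:lower}
Let $n\ge\eps^{-2}$ and $t<(\ln n)/(4\eps)$. For every local rule there is a
Cobb--Douglas market with $n$ goods on which $p^t$ is an $\eps$-equilibrium with
probability only $O(n^{-1/4}\log n)$.
\end{theorem}

\subsection{Markets of Unbounded Elasticity}

The elasticity assumption can be dropped if traders accept nearly optimal
bundles. The reason is that a WGS market can be smoothed into one of elasticity
$O(\eps^{-1}\log n)$, at a small cost to each trader.
Appendix~\ref{app:smooth} gives the proof.

\begin{theorem}
\label{thm:parallel}
\leavevmode
\begin{enumerate}
\item[(a)] There is a randomized algorithm that, for any traders whose aggregate
demand $d$ is a WGS market, finds a weak $\eps$-equilibrium with probability at
least $1-1/n$. It sees the market only through $O(\eps^{-2}\log^2n)$ successive
batches of queries to $d$. Each batch has size polynomial in $n$ and $1/\eps$.
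\item[(b)] Let the utilities be linear and non-zero, $u_i(b)=\sum_ja_{ij}b_j$, and
let $N$ be the number of non-zero $a_{ij}$ and $w_{ij}$. A weak $\eps$-equilibrium
and its bundles can be computed deterministically with $O(N\eps^{-2}\log^2n)$
operations and parallel depth $O(\eps^{-2}\log^2n\,\log N)$. Here arithmetic,
comparisons, $\exp$ and $\ln$ have unit cost.
\end{enumerate}
\end{theorem}

Neither bound depends on the magnitudes of the utilities or the endowments.

\section{Proofs of Lemmas \ref{lem:invariant}, \ref{lem:nonexp}, \ref{lem:rate}
and \ref{lem:anchor}}
\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:invariant}]
With $p=e^y$, property (B) gives
\[
V(\sS y)\le(1-\lambda)\sum_jp_j+\lambda\sum_jp_jd_j(p)\le V(y).
\]
The set $\mathcal C$ is convex because $V$ is. If $y\in\mathcal C$, then
$e^{y_j-y_j^0}\le V(y^0)/p^0_j\le e^L$ for every $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nonexp}]
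Fix $x,y$ and a good $j$. Let $c=\up{y-x}$ and $\delta=x_j+c-y_j\ge0$. We move from
$y$ to $x+c\mathbf 1$ in two stages. First raise all coordinates other than $j$.
By (GS), $d_j$ does not decrease. Then raise coordinate $j$ by $\delta$. By the
elasticity bound, $d_j$ is multiplied by at least $e^{-E\delta}$. Using (H) at the
endpoint, we get
\begin{align}
d_j(e^y)\le e^{E\delta}\,d_j(e^x).
\label{eq:demand}
\end{align}
The function $s\mapsto\ln(1-\lambda+\lambda\min\{e^s,2\})$ is non-decreasing, with
slope at most $2\lambda$. Hence $f_j(y)\le f_j(x)+2\lambda E\delta$. (This also
holds when one of the two demands is zero, since then $d_j(e^y)=0$ by
\eqref{eq:demand}.) Therefore
\[
(\sT y)_j\le y_j+\delta+f_j(x)/\alpha=(\sT x)_j+c .
\]
This proves the claim for $\sT$. The claim for $\sS$ follows by subadditivity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rate}]
For $0\le k\le l$ define
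\[
A(k,l)=\up{y^l-y^k},\qquad B(k,l)=\up{\sT y^l-y^k}.
\]
The damped map is upper non-expansive, so $A(k,l)\le A(0,l-k)\le L$. It follows
that $B(k,l)\le2L$. Expanding $y^l$ in the first quantity and $y^k$ in the second
gives
\begin{align}
A(k,l)&\le(1-\alpha)A(k,l-1)+\alpha B(k,l-1)&&(l>k),\label{eq:recA}\\
B(k,l)&\le(1-\alpha)B(k-1,l)+\alpha A(k-1,l)&&(k\ge1).\label{eq:recB}
\end{align}
In \eqref{eq:recB} we used $\up{\sT y^l-\sT y^{k-1}}\le A(k-1,l)$. Every difference
here is a later point minus an earlier one, so we never need $\up{\cdot}$ to be
symmetric.

Consider the Markov chain on states $(A,k,l)$ and $(B,k,l)$ whose transition
probabilities are the coefficients in \eqref{eq:recA} and \eqref{eq:recB}. The
states $(A,k,k)$ are absorbing, and $A(k,k)=0$. Start at $(A,t,t+1)$. The index
$k$ drops by at most one per step, so the first $t$ steps are well defined.
Iterating the two inequalities gives
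\begin{align}
A(t,t+1)\le2L\cdot\Pr[\text{not absorbed within $t$ steps}].
\label{eq:survive}
\end{align}

Let $H=l-k$ in state $(A,k,l)$, and $H=l-k+1/\alpha$ in state $(B,k,l)$. Then
$H_0=1$ and $H\ge0$, and $H=0$ exactly at absorption. From a non-absorbing
$A$-state, $H$ changes by $-1$ with probability $1-\alpha$, and by $1/\alpha-1$
with probability $\alpha$. From a $B$-state the signs are reversed. So $H$ is a
martingale. Until absorption, its increments have size at most $1/\alpha$ and
conditional variance $v=(1-\alpha)/\alpha\ge1$.

We finish with a standard hitting time estimate. Put $a=\sqrt{vt}>1$, and let
$\tau$ be the first time at which $H=0$ or $H\ge a$. Since
$\Ex H_{\tau\wedge t}=1$, we have $\Pr[H_{\tau\wedge t}\ge a]\le1/a$. Since
$H_{\tau\wedge t}\le a+1/\alpha$, we also have
\[
vt\Pr[\tau>t]\le v\,\Ex[\tau\wedge t]\le\Ex H_{\tau\wedge t}^2\le a+1/\alpha .
\]
The probability in \eqref{eq:survive} is thus at most
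\[
\frac2{\sqrt{vt}}+\frac1{\alpha vt}\le2\sqrt{\frac{2\alpha}t}+\frac2t
\le5\sqrt{\frac\alpha t}\,,
\]
where the last step uses $\alpha t\ge1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:anchor}]
Let $\Delta_s=\up{y^{s+1}-y^s}$. We show by induction that $\Delta_s\le2D/(s+2)$
for $s\le t$. First, $\Delta_0\le D/3$. For $s\ge1$,
\[
y^{s+1}-y^s=\beta_s(\sU y^s-\sU y^{s-1})+(\beta_{s+1}-\beta_s)(\sU y^s-y^0).
\]
Both coefficients are non-negative, so
\[
\Delta_s\le\frac s{s+2}\cdot\frac{2D}{s+1}+\frac{2D}{(s+2)(s+3)}\le\frac{2D}{s+2}\,.
\]
Finally, $\sU y^t-y^t=\frac2{t+3}(\sU y^t-y^0)+(y^{t+1}-y^t)$, which gives the
bound.
\end{proof}

\begin{remark}
\label{rem:limit}
Suppose some positive $p^*$ has $d(p^*)=\mathbf 1$. Then $\ln p^*$ is a fixed point
of $\sT$, so $\sT$ maps each sup norm ball around it into itself. Ishikawa
\cite{Ishikawa} proved that the damped iterates of a non-expansive self-map of a
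compact convex set converge to a fixed point. So in this case
\textsc{T\^atonnement} also converges to an exact equilibrium.
\end{remark}

\section{One-Sidedness is Critical}
\label{sec:critical}

An $\eps$-equilibrium limits the excess demand for every good, but it limits
excess supply only in value. Indeed, if (B) holds with equality, the unsold goods
are worth at most $\eps\sum_jp_j$. A direct use of \cite{BB} would bound
$\|\sS y^t-y^t\|_\infty$, and hence the excess supply of every good too. We now
show that no such bound can be polylogarithmic in $n$.

Let trader $j$ own good $j$. For $j<n$ she spends half of her income on good $j+1$
and half on good $1$. Trader $n$ spends everything on good $1$. This is a
Cobb--Douglas market with $d_{j+1}(p)=p_j/(2p_{j+1})$, and its equilibrium prices
are proportional to $2^{-j}$.

If every demand is at least $3/4$, then $p_1/p_n\ge(3/2)^{n-1}$. One round changes
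this ratio by a factor of at most $(1+\lambda)/(1-\lambda)\le e^{3\lambda}$. So,
from equal prices, some good has demand below $3/4$ in each of the first
$\Omega(n/\lambda)$ rounds. By Remark~\ref{rem:limit}, the orbit has diameter
$\Omega(n)$ in log-prices. Yet Theorem~\ref{thm:main} shows that every trader can
be nearly satisfied after $O(\lambda^{-1}\eps^{-2}\log^2n)$ rounds, while the cheap
goods are still getting cheaper.

Damping cannot be dropped either. Take two traders, each of whom owns one good and
wants only the other. With $\lambda=1$, the prices alternate between $(1,2)$ and
$(2,1)$ forever.

\paragraph{Further directions.}
Our lower bounds match the upper bounds when $E$ is constant. We have not
determined the best dependence on $E$, or the best number of batches in
Theorem~\ref{thm:parallel}. Appendix~\ref{app:async} gives a polylogarithmic bound
for asynchronous sellers, but it needs a smaller step size and applies at a
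prescribed time. It would be good to remove both restrictions, and to treat the
ongoing markets of \cite{CF}, where trade takes place out of equilibrium.

\appendix

\section{Proof of Theorem~\ref{thm:parallel}}
\label{app:smooth}

We smooth the market by giving each good a small random discount. Random
perturbation is a familiar way to smooth demand; see \cite{Borgs} for its use in
auctions. The distribution below is chosen to give a bound on elasticity.

Let $K=2(1+\ln n)/\eps$. Let $\eta_1,\ldots,\eta_n$ be independent, with density
$Ks^{K-1}$ on $(0,1]$. Given $p$, put $q_j=\eta_jp_j$ and
\[
\tilde b_{ij}(p)=\Ex[\eta_j\,b_{ij}(q)],\qquad
\tilde d_j(p)=\sum_i\tilde b_{ij}(p)=\Ex[\eta_j\,d_j(q)].
\]

\begin{lemma}
\label{lem:smooth}
The function $\tilde d$ is a WGS market of elasticity at most $K+1$. Each of its
$\eps$-equilibria is a weak $\eps$-equilibrium of the original market.
\end{lemma}

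\begin{proof}
Properties (H) and (GS) hold for each fixed $\eta$, and so hold in expectation.
Next,
\[
p\cdot\tilde b_i(p)=\Ex[q\cdot b_i(q)]\le\Ex[q\cdot w_i]\le p\cdot w_i .
\]
So the bundles are affordable, and summing over $i$ gives (B). For the elasticity,
fix the other prices and write $g(s)$ for the expectation of $d_j(q)$ when $q_j$ is
replaced by $s$. A change of variable gives
$p_j^{K+1}\tilde d_j(p)=K\int_0^{p_j}s^Kg(s)\,ds$, which is non-decreasing in $p_j$.

It remains to show that $\tilde b_i(p)$ is nearly optimal. Let
$\theta=\min_j\eta_j$, so that $\theta p\le q\le p$. The bundle $\theta b_i(p)$ is
affordable at prices $q$. Concavity and $u_i(0)\ge0$ give
$u_i(\theta b)\ge\theta u_i(b)$ for every $b$. By Jensen's inequality and
monotonicity,
\[
u_i(\tilde b_i(p))\ge\Ex\,u_i(\theta b_i(q))\ge\Ex[\theta\,u_i(b_i(q))]
\ge\Ex[\theta^2]\,u_i(b_i(p)).
\]
Finally, $-K\ln\theta$ is the maximum of $n$ independent standard exponential
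variables, so its mean is at most $1+\ln n$. Hence
$\Ex[\theta^2]\ge1+2\,\Ex\ln\theta\ge1-\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parallel}(a)]
Let $\sS$ be the update map of $\tilde d$, with $\lambda=1/(4(K+1))$. Put
\[
D=\ln(2n),\qquad T=\lceil10D/(\lambda\eps)\rceil=O(\eps^{-2}\log^2n).
\]
We will estimate $\tilde d$ by sampling. To keep the samples bounded, we impose a
price floor:
\[
(\sU y)_j=\max\{(\sS y)_j,\,-\ln(T+1)\}.
\]
This map is upper non-expansive. By Lemma~\ref{lem:invariant},
$V(\sU y)\le V(y)+n/(T+1)$.

First consider the exact iteration \eqref{eq:halpern} from $y^0=0$. By convexity of
$V$ and induction, $V(y^s)\le n+sn/(T+1)$. For $s\le T$ we therefore have
$V(y^s)\le2n$ and $V(\sU y^s)\le2n$, and all prices are at least $1/(T+1)$.
Lemma~\ref{lem:anchor} gives $\up{\sU y^T-y^T}\le\frac25\lambda\eps$.

Now let $\hat y^s$ be the iterates when each evaluation of $\sU$ has an error of at
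most $\zeta=\lambda\eps/(5T)$ in sup norm. By non-expansiveness,
$\|\hat y^s-y^s\|_\infty\le s\zeta\le\lambda\eps/5$. Since $\sS\le\sU$
coordinatewise,
\[
\up{\sS\hat y^T-\hat y^T}\le\up{\sU\hat y^T-\hat y^T}
\le\tfrac25\lambda\eps+2T\zeta=\tfrac45\lambda\eps .
\]
By \eqref{eq:test} and Lemma~\ref{lem:smooth}, $e^{\hat y^T}$ is a weak
$\eps$-equilibrium.

To evaluate $\sU$ to accuracy $\zeta$, it suffices to know each $\tilde d_j$ to
accuracy $\zeta$. Suppose all earlier estimates were this accurate, and let
$p=e^{\hat y^s}$. One query gives a sample $\eta_jd_j(q)$ for every $j$. By (B),
\[
0\le\eta_jd_j(q)\le\frac{\sum_kp_k}{p_j}\le2n(T+1)\,e^{2\lambda\eps/5}\le3n(T+1).
\]
By Hoeffding's inequality, a batch of $O((nT/\zeta)^2\log(nT))$ independent queries
achieves accuracy $\zeta$ for all goods with probability at least $1-1/(nT)$. A
union bound over the $T$ batches completes the proof.
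\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parallel}(b)]
Here the usual CES approximation of linear utilities replaces sampling. Now let
$K=(\ln n)/\eps$ and $r_{ij}=a_{ij}/p_j$. Let trader $i$ spend the fraction
$r_{ij}^K/\sum_kr_{ik}^K$ of her income on good $j$. The aggregate demand is
\eqref{eq:ces} with $c_{ij}=a_{ij}^K$ and $\sigma_i=K+1$. By the power mean
inequality, her utility per unit of income is
\[
\frac{\sum_jr_{ij}^{K+1}}{\sum_jr_{ij}^K}\ge\Bigl(\frac1n\sum_jr_{ij}^K\Bigr)^{1/K}
\ge e^{-\eps}\max_jr_{ij},
\]
while the best possible is $\max_jr_{ij}$. So an $\eps$-equilibrium of this CES
market is a weak $\eps$-equilibrium of the linear one. Theorem~\ref{thm:anchor}
finds one from equal prices in $\lceil20(K+1)(\ln n)/\eps\rceil$ rounds. A round
takes $O(N)$ operations and depth $O(\log N)$.
\end{proof}

\section{A Lower Bound for All Local Rules}
\label{app:lower}

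\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $n$ is large. Let $k=\lceil(\ln n)/(4\eps)\rceil$ and
$M=\lfloor n/k\rfloor$. Then $t<k$ and $(1+\eps)^k\le en^{1/4}$. Since
$n\ge\eps^{-2}$, we have $M=\Omega(\sqrt n/\log n)$.

Arrange $Mk$ of the goods in $M$ paths, and name them $(a,l)$ with $1\le a\le M$ and
$1\le l\le k$. Each good has its own owner. The owners of the remaining goods want
only their own good. For $l<k$, the owner of $(a,l)$ spends all her income on
$(a,l+1)$. One path $s$ is special. For $a\ne s$, the owner of $(a,k)$ spends all her
income on $(s,1)$. The owner of $(s,k)$ divides hers equally among the goods $(a,1)$
with $a\ne s$. This defines one Cobb--Douglas market for each $s$.

Fix the random string. For $l\ge2$ the demand for $(a,l)$ is $p_{a,l-1}/p_{a,l}$ in
all $M$ markets. By induction on $\tau$, the price $p^\tau_{a,l}$ does not depend on
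$s$ when $\tau<l$. In particular, the numbers $z_a=p^t_{a,k}$ do not depend on $s$.

If $p^t$ is an $\eps$-equilibrium of market $s$, then
\[
\sum_{a\ne s}z_a\le(1+\eps)\,p^t_{s,1}\le(1+\eps)^2p^t_{s,2}\le\cdots\le(1+\eps)^kz_s .
\]
This says that $z_s\ge\sum_az_a/(1+(1+\eps)^k)$, which can hold for at most
$1+(1+\eps)^k$ values of $s$. Averaging over the random string, some market has
success probability at most $(1+en^{1/4})/M=O(n^{-1/4}\log n)$.
\end{proof}

\section{An Example Showing that Theorem~\ref{thm:main} is Tight}
\label{app:tight}

We build a chain of goods along which a rise in log-prices of height $\Theta(h)$
travels. The rise spreads out only at the rate of a random walk. The market is
specified by its aggregate demand.

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Let $c=40\eps\le1/2$, $\gamma=e^{-c}$ and $W=\lceil h/c\rceil\ge1400$. Put
\[
t_1=\Bigl\lceil\frac{W^2}{1000\lambda}\Bigr\rceil,\qquad
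t_2=t_1+\Bigl\lceil\frac{2W}\lambda\Bigr\rceil,\qquad
J=\lceil\lambda t_1\rceil+W,\qquad\kappa=\frac1{8W^4}\,.
\]
Then $\lambda t_2\le W^2/400$ and $J\le W^2$.

\emph{The market.} The concave function $\ell(r)=1+(r^\lambda-1)/\lambda$ satisfies
$1+\ln r\le\ell(r)\le r$. Define a continuous increasing function $\phi$ as follows.
It equals $\ell$ on $[1,e^{c/4}]$ and the chord of $\ell$ on $[\gamma,1]$. On each of
$(0,\gamma]$ and $[e^{c/4},\infty)$ it is proportional to $r$. The chord has slope
between $1$ and $c/(1-\gamma)$, and elsewhere $\phi'\le1$. Away from the three
breakpoints we therefore have
\begin{align}
\gamma\phi'(r)\le\frac c{e^c-1}\le1-\frac c3,\qquad
\phi(r)-r\phi'(r)\le\frac c3,\qquad
\frac{r\phi'(r)}{\phi(r)}\le2 .
\label{eq:phi}
\end{align}
For the second bound, note that $\phi-r\phi'$ lies in $[0,r-1]$ on $[1,e^{c/4}]$, is
non-positive on the chord, and is zero elsewhere. The ratio in the third bound thus
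exceeds $1$ only on the chord. There it is largest at $r=\gamma$, where it is at most
$1/\ell(\gamma)\le2$.

The goods are $0,1,\ldots,J$. Let $d_1=\phi(\gamma\kappa p_0/p_1)$ and
$d_j=\phi(\gamma p_{j-1}/p_j)$ for $j\ge2$. Define $d_0$ by
\[
p_0d_0=\sum_{k\ge0}p_k-\sum_{j\ge1}p_jd_j .
\]
By \eqref{eq:phi}, each partial derivative of the right side is at least
$1-c/3-(1-c/3)=0$. So the right side is non-decreasing in every price. Being
homogeneous of degree one, it is also non-negative. Hence $d$ is a WGS market of
elasticity at most $2$.

\emph{The starting prices.} Use the coordinates $v_0=\ln(\kappa p_0)$ and
$v_j=\ln p_j+cj$ for $j\ge1$. Writing $x_+=\max\{x,0\}$, define
\[
G^-(x)=-\tfrac c4\min\{x_+,W\},\qquad G^+(x)=G^-(x)+c\,(x-2W)_+ ,
\]
and start from $v_j^0=G^+(j)$. Then $p_0^0=8W^4$, and all other prices lie in
$[e^{-9cW/4},1]$, with the lower end attained at $j=J\ge2W$. So
$L=9cW/4+O(\log W)=\Theta(h)$.

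\emph{Good $0$ hardly moves.} We claim that $\kappa p_0\in[1/2,3/2]$ up to time
$t_2$. Let $Q=\sum_{j\ge1}p_j$. By \eqref{eq:phi}, $\phi(r)\le r/\gamma$, so
$\sum_{j\ge1}p_jd_j\le Q+\kappa p_0$. While the claim holds, $Q$ therefore grows by
at most $2\lambda$ per round and stays below $3W^2$. Then
$|p_0(d_0-1)|\le4W^2$, so $p_0$ changes by at most $4\lambda W^2$ per round. Its
total change is at most $4W^4=1/(2\kappa)$. The claim follows by induction, and gives
$|v_0^t|\le1$ for $t\le t_2$.

\emph{The other goods.} For $j\ge1$ the update is
$v_j\leftarrow v_j+F(v_{j-1}-v_j)$, where
\[
F(g)=\ln\bigl(1-\lambda+\lambda\min\{\phi(e^g),2\}\bigr).
\]
The slope of $F$ lies in $[0,4\lambda]\subseteq[0,1]$. So the update is monotone in
$(v_{j-1},v_j)$, and it commutes with adding constants. Moreover, $F(g)=\lambda g$ on
$[0,c/4]$, and $F(g)\le\lambda g$ on $[-c,0]$.

Let $Z_t$ be binomial with parameters $t$ and $\lambda$. The arrays
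$\Ex\,G^\pm(j-Z_t)$ vanish at $j=0$ and follow the update with $F(g)$ replaced by
$\lambda g$. Their differences $g$ lie in $[0,c/4]$ for $G^-$, and in $[-c,c/4]$ for
$G^+$. By induction on $t\le t_2$,
\[
\Ex\,G^-(j-Z_t)-1\le v_j^t\le\Ex\,G^+(j-Z_t)+1 .
\]
Both $G^\pm$ are $c$-Lipschitz, and $\Ex|Z_t-\lambda t|\le\sqrt{\lambda t}\le W/20$.
Also $J-\lambda t_1\in[W,2W]$ and $J-\lambda t_2\le0$. Hence
\[
v_J^{t_2}-v_J^{t_1}\ge\frac{cW}4-\frac{2cW}{20}-2\ge\frac{cW}{10}\,.
\]
Since $t_2-t_1\le3W/\lambda$, some round $t\ge t_1$ raises $v_J$ by at least
$c\lambda/30$. In that round $d_J(p^t)-1\ge c/30>\eps$. Finally,
$t_1=\Omega(L^2/(\lambda\eps^2))$.
\end{proof}

\section{Asynchronous Updates}
\label{app:async}

Following \cite{CFR}, let each step be proportional to the time that has elapsed.
Seller $j$ updates at her own times $0=\tau_0<\tau_1<\cdots$, which tend to infinity
and have gaps of at most one. At $\tau_r$, for $r\ge1$, she multiplies her price by
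$1+\lambda(\tau_r-\tau_{r-1})\min\{d_j-1,1\}$. Here $d_j$ is the demand for her good
at an arbitrary instant of $[\tau_{r-1},\tau_r)$.

\begin{propo}
There is an absolute constant $c_0>0$ with the following property. In a WGS market
of elasticity at most $E$, let $\lambda=c_0\eps^3/(E^3L^2)$. Then, for every
schedule, the prices at time
$T=\lceil1280EL^2/(\lambda\eps^2)\rceil=O(E^4L^4/\eps^5)$ are an $\eps$-equilibrium.
\end{propo}

\begin{proof}
If $\|y-x\|_\infty\le\rho$, then \eqref{eq:demand} holds with $\delta\le2\rho$. So
$\min\{d_j,2\}$ is a $4E$-Lipschitz function of the log-prices in sup norm.

Let $\hat y_j(\tau)$ interpolate the log-price of good $j$ linearly between its update
times. Its slope is at most $2\lambda$ in absolute value, and it is always within
$2\lambda$ of the actual log-price. At any time in $[s,s+1]$, this slope equals
$\lambda\min\{d_j-1,1\}+O(\lambda^2)$, with $d_j$ evaluated at log-prices within
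$O(\lambda)$ of $\hat y(s)$. It therefore equals $f_j(\hat y(s))+O(\lambda^2E)$.
Integrating over $[s,s+1]$ gives
\[
\|\hat y(s+1)-\sS\hat y(s)\|_\infty=O(\lambda^2E).
\]
Since $\sS$ is non-expansive, the log-prices at time $T$ are within $O(\lambda^2ET)$
of the synchronous iterate $y^T$. The truncated demands at the two points differ by
$O(\lambda^2E^2T)=O(c_0\eps)$, which is at most $\eps/2$ for small $c_0$. By
Theorem~\ref{thm:main}, $e^{y^T}$ is an $(\eps/2)$-equilibrium, and the result
follows.
\end{proof}

\end{document}
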